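\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cV{\mathcal V}
\newcommand\cY{\mathcal Y}
\newcommand\BB{\mathfrak B}
\renewcommand\t{\mathfrak t}
\newcommand\eps{\varepsilon}
\newcommand\half{\tfrac12}
\newcommand\beps{\bar\eta}
\newcommand\VW{\mathsf{VW}}
\newcommand\ZZ{\mathsf Z}
\newcommand\uu{\mathsf u}
\newcommand\vir{\mathrm{vir}}
\newcommand\vd{\mathrm{vd}}
\newcommand\mon{\mathrm{mon}}
\newcommand\ins{\mathrm{ins}}
\newcommand\tot{\mathrm{tot}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
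\newcommand\Ext{\operatorname{Ext}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\beq[1]{\begin{equation}\label{#1}}
\newcommand\eeq{\end{equation}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\title{Vafa-Witten invariants for families of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a smooth projective family of surfaces, virtual localisation on the moduli spaces of rank 2 Higgs pairs of odd degree produces classes in the Chow ring of the base.

When the fibres have $H_1=0$ and $p_g>0$ we compute these classes modulo Noether-Lefschetz cycles, and so exactly in every codimension less than $p_g$. Their generating series is a modular form, built from the Seiberg-Witten cycles of the family and a single universal power series. The formula obeys S-duality.
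\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Tanaka and Thomas \cite{TT1,TT2} define the Vafa-Witten invariants of a projective surface by $\C^*$ localisation on the moduli space of Higgs pairs. S-duality \cite{VW} predicts that these numbers are the Fourier coefficients of a modular form. When the surface moves in a family, the numbers are only the codimension 0 parts of algebraic cycles on the base. We show that modularity holds for the cycles.

\subsection{Families}
Let $\pi\colon S\to B$ be a smooth projective family of connected surfaces over a smooth connected quasi-projective complex variety. Assume the fibres have $H_1(\,\cdot\,,\Z)=0$ and $p_g>0$. Write $K$ for the relative canonical class, $c_2=c_2(T_{S/B})$, and $\chi,\,e$ for the holomorphic and topological Euler characteristics of a fibre. Fix a relative polarisation $H$ and a line bundle $L$ whose degree $LH$ on the fibres is \emph{odd}.

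Let $\cN_n\to B$ be the relative moduli space of stable rank 2 Higgs pairs
$$
(E,\phi),\qquad \det E\cong L,\quad \phi\in\Hom(E,E\otimes K)_0,\quad n=c_2(E)-\tfrac14L^2.
$$
Up to a $\mu_2$-gerbe it is open in the relative $(-1)$-shifted cotangent bundle of the stack of sheaves with determinant $L$. This gives it the relative form of the obstruction theory of \cite{TT1}. The fixed locus of the $\C^*$ action scaling $\phi$ is proper over $B$. Setting the equivariant parameter to 1, and writing $\rho$ for any projection to $B$, we define
\beq{VWdef}
\VW_n\ :=\ \rho_*\left(\frac{[\cN_n^{\C^*}]^{\vir}}{e(N^{\vir})}\right)\ \in\ A^*(B).
\eeq
The fixed locus consists of the \emph{monopole branch} $\phi\ne0$ and the \emph{instanton branch} $\cM_n$ of stable sheaves, of relative virtual dimension $\vd=4n-3\chi$. In codimension $k$ the latter contributes
$$
\rho_*\big(c_{\vd+k}(\Omega^{\vir})\cap[\cM_n]^{\vir}\big).
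$$
For $k>0$ this is supported on the surfaces which carry obstructed sheaves. When $\vd=-k$ it is the virtual class of the locus of surfaces which carry any stable sheaf with these invariants. With the usual normalisation, the partition function is
$$
\ZZ_L(\tau)\ :=\ \frac12\sum_n(-1)^{\vd}\,\VW_n\,q^{\,n-\chi+K^2/12},\qquad q=e^{2\pi i\tau}.
$$

\subsection{The formula}
Let $\beta$ index the connected components $\Pic_\beta$ of $\Pic(S/B)$. They are finite over $B$, with obstruction bundle $R^2\pi_*\cO_S$. Cap their virtual cycles with arbitrary operational Chow classes and push down to $B$. We call the results \emph{Noether-Lefschetz cycles}, and let $\bar A(B)$ be the quotient of $A^*(B)$ by their span. They have codimension $\ge p_g$, so
$$
\bar A^k(B)\ =\ A^k(B)\quad\text{for }k<p_g.
$$

Over $\Pic_\beta$ lies the Hilbert scheme of curves $S_\beta$, with universal divisor $\cD$ and relative virtual tangent bundle $R\pi_*\cO_\cD(\cD)$. Its virtual cycle is the \emph{Seiberg-Witten cycle}, of relative dimension $d_\beta=\half\beta(\beta-K)$. Put $b:=\cD-K/2$ on $S\times_BS_\beta$.

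In Section \ref{blow} we construct a universal series $G(r)\in\Q[r][\![b,K,c_2]\!]$, by a recursion which computes it to any order. It begins
\beq{G3}
G(r)\ =\ \frac{b^2K}4+\frac{K^3}{16}-\frac r{16}\big(4b^3+2c_2b+3K^2b\big)+\cdots.
\eeq
Given $\Phi_0,\Phi_1$, set $x=\Phi_1/\Phi_0$ and $r=(1+x^4)/(1-x^4)$, and define
\beq{bracket}
\langle\beta\,|\,\Phi_0,\Phi_1\rangle\ :=\ \frac{\big(2x^2-2x^{-2}\big)^{d_\beta}}{\Phi_0^{\,\beta K}\,\Phi_1^{\,K^2-\beta K}}\ \rho_*\Big(e^{\pi_*G(r)}\cap[S_\beta]^{\vir}\Big).
\eeq
We evaluate this at three points. With $\theta_c=\sum_{k\in\Z+c/2}q^{k^2}$ and $\eta=\eta(\tau)$, put
\begin{align*}
V_\beta\ &:=\ \big(2\eta(2\tau)^{12}\big)^{-\chi}\,\Big\langle\beta\,\Big|\,\frac{\theta_0}{\eta^2},\,\frac{\theta_1}{\eta^2}\Big\rangle,\\
U_\beta\ &:=\ \big(2\eta(\tfrac\tau2)^{12}\big)^{-\chi}\,\Big\langle\beta\,\Big|\,\frac{\theta_0-\theta_1}{2\eta^2},\,\frac{\theta_0+\theta_1}{2\eta^2}\Big\rangle,\\
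U'_\beta\ &:=\ \big(2\eta(\tfrac{\tau+1}2)^{12}\big)^{-\chi}\,\Big\langle\beta\,\Big|\,\frac{\theta_0-i\theta_1}{2\eta^2},\,\frac{\theta_0+i\theta_1}{2\eta^2}\Big\rangle.
\end{align*}

\begin{thm}\label{main}
With coefficients in $\bar A(B)$, and so in $A^k(B)$ for each $k<p_g$,
\beq{formula}
\ZZ_L\ =\ \frac12\sum_{\beta\equiv K-L\ \mathrm{mod}\ 2}V_\beta\ +\ \sum_\beta(-1)^{\beta L}\Big(U_\beta+i^{L^2}U'_\beta\Big).
\eeq
Only finitely many $\beta$ contribute. The first sum comes from the monopole branch and the second from the instanton branch.
\end{thm}

For example $S_0=B$. By \eqref{G3} the term $\beta=0$ is its value for a single surface, multiplied by
$$
1+\frac\kappa8+\frac r8\,(\kappa+12\lambda_1)+\cdots,\qquad \kappa=\pi_*K^3,\quad\lambda_1=c_1(\pi_*K).
$$
Here $r$ is a different modular function in each of $V_0,\,U_0,\,U_0'$. So in general the higher codimension parts of $\ZZ_L$ are not multiples of the numerical partition function.

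\subsection{Modularity}
The right hand side of \eqref{formula} depends on $L$ only through its class $w$ in the mod 2 cohomology of a fibre. After a finite \'etale base change the monodromy on this cohomology is trivial, and we use \eqref{formula} to define $\ZZ_w$ for every $w$.

\begin{thm}\label{Sdual}
The coefficients of $\ZZ_L$ lie in a finite dimensional subspace of $\bar A(B)$ and do not depend on $H$. With values in this subspace, $\ZZ_L$ is a weakly holomorphic modular form of weight $-e/2$. Moreover
$$
\ZZ_w(-1/\tau)\ =\ (-1)^\chi\Big(\frac\tau i\Big)^{-e/2}\,2^{-b_2/2}\sum_{w'}(-1)^{ww'}\,\ZZ_{w'}(\tau).
$$
\end{thm}

There are two limitations besides the rank. We identify $\ZZ_w$ with a count of sheaves only when $w$ comes from a line bundle of odd degree. (For $w=0$ on a K3 surface, \eqref{formula} does agree with the semistable calculation of \cite{TT2}.) And we do not determine the Noether-Lefschetz corrections which begin in codimension $p_g$. We expect these to be mock modular, by analogy with the $u$-plane integral of \cite{MW} for a single surface with $p_g=0$.

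\subsection{Earlier work}
When $B$ is a point, \eqref{formula} is the formula predicted by Vafa-Witten and Dijkgraaf-Park-Schroers \cite{VW,DPS}. Its instanton half is the conjecture of G\"ottsche-Kool \cite{GK} on virtual Euler characteristics, which we do not assume. Its monopole half was proved by Arbesfeld-Kool-Laarakker \cite{AKL}, building on \cite{GT,La} and the blow-up formula of Kuhn-Leigh-Tanaka \cite{KLT}. Our concern is positive codimension, where we know of no earlier formula, even a conjectural one.

For one surface there are three universal series to find on each branch. For a family there are infinitely many: all the Taylor coefficients of a Nekrasov partition function at a degenerate point. We show that they are determined by the two blow-up equations used in \cite{AKL} (Section \ref{blow}). Solving such equations order by order is familiar in physics \cite{HSW}. This settles the monopole branch (Section \ref{monsec}).

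On the instanton branch we use Mochizuki's pairs \cite{Mo}, in the simplified form of Kool-Manschot-Thomas \cite{KMT}. From G\"ottsche-Nakajima-Yoshioka's proof of Witten's conjecture \cite{GNY} we take the idea of reading the result as a residue on a rational curve, moving the contour, and varying the twist to remove an unwanted pole. They need only the leading terms of the partition function. In Section \ref{flav} we continue all of its terms along this curve, and find at the far end a \emph{second solution of the same blow-up equations}. This is why one series $G$ governs both branches.

\medskip\noindent\textbf{Notation.}
Chow groups have rational coefficients, extended to $\C$ when needed. Products of two divisor classes appearing as numbers are intersection numbers on a fibre. We write $\chi(\beta)=\chi+d_\beta$ and $\beps(q)=\prod_{k\ge1}(1-q^k)$. Base changes of $\pi$ are also called $\pi$, and Hilbert schemes and their products are relative to $B$. The weight one character of $\C^*$ is $\t$.

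\section{Curves and nested Hilbert schemes}

The first two lemmas are known for a single surface \cite{DKO,GT}; see also \cite{DG}. To prove them in families we may pull back along $S\to B$ and along affine bundles, since this is split injective on Chow groups. So we assume that $B$ is affine and that there is a Poincar\'e bundle $\cL$. Then the derived Picard scheme is the spectrum of a nonpositively graded cdga $\mathsf R$ with bounded cohomology. The complex $W=R\pi_*\cL$ is a dg module generated by projective modules $W_0,W_1,W_2$ in degrees $0,1,2$. The quasi-smooth derived schemes underlying $S_\beta$ and $S_{K-\beta}$ are the spaces of lines $\PP(W)$ and $\PP(W^\vee[-2])$.

\begin{lem}\label{dual}
Let $P(b)$ be a polynomial in the classes $\pi_*(b^i\alpha)$, $\alpha\in A^*(S)$. Then in $\bar A(B)$,
$$
\rho_*\big(P(b)\cap[S_\beta]^{\vir}\big)\ =\ (-1)^{\chi(\beta)}\rho_*\big(P(-b)\cap[S_{K-\beta}]^{\vir}\big).
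$$
\end{lem}

\begin{proof}
Let $p,p'$ be the projections of $S_\beta,\,S_{K-\beta}$ to $\Pic_\beta$. Let $\Gamma=\bigoplus\Gamma_j$ be the local cohomology of $\Sym W^\vee$ along the ideal generated by $W_0^\vee$. There are exact triangles
$$
\Gamma_j\longrightarrow\Sym^jW^\vee\longrightarrow Rp_*\cO(j).
$$
Similarly $Rp'_*\cO(j)$ is computed by the local cohomology $\Gamma'$ of $\Sym(W[2])$ along the ideal generated by $W_2$.

Regrade $\Gamma'$ by twice its weight. Then $\Gamma$ and $\Gamma'$ are both modules over the Weyl superalgebra of $W\oplus W^\vee$. Each is freely generated by a line annihilated by $W_0^\vee\oplus W_1\oplus W_2$, namely $\det W_0$ and $\det W_1\otimes\det W_2^\vee$ respectively. On each, the differential is that of $\mathsf R$ plus the action of the quadratic element given by the differential of $W$. There is no normal ordering constant, as it would lie in $\mathsf R^1=0$. Hence
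$$
\Gamma_j\ \cong\ \Gamma'_{-j-\chi(\beta)}\otimes\det W
$$
up to a shift of the parity of $\chi(\beta)$. So in $K_0(\Pic_\beta)$, the classes
$$
p_*\cO^{\vir}(j)\quad\text{and}\quad(-1)^{\chi(\beta)}\det W\otimes p'_*\cO^{\vir}(-j-\chi(\beta))
$$
differ by $\cO^{\vir}_{\Pic_\beta}$ tensored with a perfect complex.

Apply virtual Riemann-Roch \cite{FG}. With $\xi,\xi'$ the two hyperplane classes, it gives
$$
p_*\big(f(\xi)\cap[S_\beta]^{\vir}\big)\ \equiv\ (-1)^{\chi(\beta)}p'_*\big(f(-\xi')\cap[S_{K-\beta}]^{\vir}\big)
$$
modulo $A^*\cap[\Pic_\beta]^{\vir}$, for $f(\xi)=e^{j\xi}\operatorname{td}(W\otimes e^\xi)$ and all $j\in\Z$. The Todd class is invertible, so this holds for every polynomial $f$ with coefficients in $A^*(\Pic_\beta)$. Finally $b=c_1(\cL)-K/2+\xi$ on $S_\beta$, while $-b=c_1(\cL)-K/2-\xi'$ on $S_{K-\beta}$.
\end{proof}

In particular $\beta$ contributes to $\bar A(B)$ only if $0\le\beta H\le KH$ and $d_\beta\ge-\dim B$. By the Hodge index theorem this leaves finitely many components.

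Now let $\iota\colon S_\beta^{[n_0,n_1]}\hookrightarrow S_\beta\times S^{[n_0]}\times S^{[n_1]}$ be the locus where $I_0(-\cD)\subset I_1$. We give it the derived structure of $\PP(W')$, where $W'=R\Hom_\pi(I_0,I_1\otimes\cL)$. For a line bundle $M$ set
$$
\mathsf E_{ij}(M)\ :=\ R\pi_*M-R\Hom_\pi(I_i,I_j\otimes M).
$$

\begin{lem}\label{nest}
$\iota_*\big[S_\beta^{[n_0,n_1]}\big]^{\vir}=c_{n_0+n_1}\big(\mathsf E_{01}(\cO(\cD))\big)\cap\big[S_\beta\times S^{[n_0]}\times S^{[n_1]}\big]^{\vir}$.
\end{lem}

\begin{proof}
Pull back to an affine bundle over $S^{[n_0]}\times S^{[n_1]}$ with affine total space. Writing $I_i=\{\cO\to\cO_{Z_i}\}$ filters $W'$, with sub $K_1[-1]$, middle piece $W\oplus J$ and quotient $K_0[-1]$. Here
$$
K_1=\pi_*(\cL|_{Z_1}),\quad J=R\Hom_\pi(\cO_{Z_0},\cL|_{Z_1}),\quad K_0=\Ext^2_\pi(\cO_{Z_0},\cL).
$$
The $K_i$ are vector bundles and $J$ has generators in degrees $0,1,2$. For degree reasons the only maps connecting the pieces are $W_0\oplus J_0\to K_1$ and $K_0\to W_2\oplus J_2$. We may therefore multiply the component $K_0\to W_2$ by $s\in\C$, giving a family of complexes $W'_s$.

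At each point $H^0(J)\to K_1$ is injective and $K_0\to H^2(J)$ is onto. So a nonzero element of $H^0(W'_s)$ has a nonzero component $\sigma\in H^0(W)$, and $H^2(W)\to H^2(W'_s)$ is onto. Now $H^2(\cO_S)$ acts by zero on the cohomology of $J$, and maps onto $H^2(W)$ by $\sigma$. Thus the $\PP(W'_s)$ form a family of quasi-smooth derived schemes, whose truncations are closed in $S_\beta\times S^{[n_0]}\times S^{[n_1]}$. Their virtual cycles there are independent of $s$.

When $s=0$ the pieces $K_0,J,K_1$ form a subcomplex $\mathsf E[-1]$. By the same injectivity and surjectivity, $\mathsf E$ is a vector bundle, of class $W-W'$. So $\PP(W'_0)$ is the derived zero locus in $\PP(W)$ of a section of $\mathsf E(1)$.
\end{proof}

Fix some line bundles on $S$, and let $M$ range over monomials in them and $K$. By a \emph{tautological series} we mean a generating series over $(n_0,n_1)$, with constant term 1, of power series in the Chern classes of the $\mathsf E_{ij}(M)$ and $\pi_*(M|_{Z_i})$. It can also be integrated equivariantly when the surface is a disjoint union of copies of $\C^2$. Call it \emph{multiplicative} if that integral is the product of the integrals $Z_{\C^2}$ over the copies. Let $\eps_1,\eps_2$ be the tangent weights of $\C^2$, and $\eps=\eps_1+\eps_2$.

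\begin{lem}\label{univ}
For a multiplicative series, $F=\eps_1\eps_2\log Z_{\C^2}$ is a power series in $\eps,\,\eps_1\eps_2$ and the weights of the line bundles. For any family of surfaces the series pushes down to $\exp\pi_*F$, where we substitute $-K,\,c_2$ and the first Chern classes for these variables.
\end{lem}

\begin{proof}
The induction of Ellingsrud-G\"ottsche-Lehn \cite{EGL} trades points of a Hilbert scheme for factors of $S$. It uses only the description of $S^{[n,n+1]}$ as the projectivised universal ideal and the exact sequence relating its two ideals. So it applies over any base, and equivariantly to unions of planes. In both cases it expresses the pushdown by the same universal polynomials in the classes $\kappa_p=\pi_*p$, for $p$ a monomial.

On a union of planes with independent weights, $\kappa_p$ is the sum of $p/\eps_1\eps_2$ over the copies. These power sums become algebraically independent as the number of copies grows. Multiplicativity therefore forces the logarithm of the universal series to be linear in the $\kappa_p$, and a single plane identifies its coefficients.
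\end{proof}

The contributions of line bundles take the same form. Define
$$
\gamma(X):=\prod_{i=1}^2\frac{\eps_i\partial_X/2}{\sinh(\eps_i\partial_X/2)}\,\Big(\frac{X^2}2\log X-\frac{3X^2}4\Big),\qquad\varrho(X):=\frac{X^2}2-\frac{\eps_1^2+\eps_2^2}{24}.
$$
Then $\gamma(-X)=\gamma(X)+i\pi\varrho(X)$. If $M$ has nonzero equivariant weight and $X=c_1(M)-K/2$, Grothendieck-Riemann-Roch gives
\beq{GRR}
e(R\pi_*M)=\exp\pi_*\gamma(X),\qquad\chi(M)=\pi_*\varrho(X).
\eeq
For a sum of two line bundles with Chern classes $\pm a$ we will meet
$$
F^{\mathrm{vec}}:=\gamma(2a+\eps/2)+\gamma(2a-\eps/2).
$$
Indeed if $c_1(M)=-2a$, then
\beq{vec}
e(R\pi_*M)\,e(R\pi_*M^{-1})=(-1)^{\chi(M)}\exp\pi_*F^{\mathrm{vec}}.
\eeq

\section{Blow-up equations}\label{blow}

\subsection{The blow-up operator}
Let $C\subset\widehat\C^2$ be the exceptional curve of the blow up of the origin. The two fixed points have tangent weights $\eps'=(\eps_1,\eps_2-\eps_1)$ and $\eps''=(\eps_1-\eps_2,\eps_2)$, and $[C]$ restricts to them as $\eps_1$ and $\eps_2$. Let $F(\eps_1,\eps_2;\mathbf x)$ be symmetric in the $\eps_i$. For a vector $\mathbf v$ of \emph{fluxes}, one for each variable in $\mathbf x$, put
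$$
\BB_{\mathbf v}F\ :=\ \frac{F(\eps';\mathbf x+\eps_1\mathbf v)}{\eps_1(\eps_2-\eps_1)}+\frac{F(\eps'';\mathbf x+\eps_2\mathbf v)}{\eps_2(\eps_1-\eps_2)}-\frac{F(\eps_1,\eps_2;\mathbf x)}{\eps_1\eps_2}\,.
$$
Also write $\int_Cg=\big(g(\eps')-g(\eps'')\big)/(\eps_2-\eps_1)$.

Call $F$ \emph{even} if it is invariant under $(\eps_1,\eps_2)\mapsto(-\eps_1,-\eps_2)$. Then we write $F=F_0+F_2+\cdots$ by degree in the $\eps_i$, with $F_2=f_e\,\eps_1\eps_2+f_K\,\eps^2$. Taylor's formula gives
\beq{taylor}
\BB_{\mathbf v}F=\Big(\!-\half\partial_{\mathbf v}^2F_0+f_e-f_K\Big)+\eps\Big(\partial_{\mathbf v}(f_e+f_K)-\tfrac16\partial^3_{\mathbf v}F_0\Big)+\cdots.
\eeq
The terms of positive degree involve only derivatives of order $\ge3$ of $F_0$, of order $\ge1$ of $F_2$, and the $F_j$ with $j\ge4$. The latter first enter as
\beq{enter}
\BB_0F_j\ \text{ in degree }j-2,\qquad\partial_{\mathbf v}\!\int_CF_j\ \text{ in degree }j-1.
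\eeq

\begin{lem}\label{inj}
A symmetric homogeneous polynomial $g(\eps_1,\eps_2)$ of positive degree is determined by $\BB_0g$ and $\int_Cg$.
\end{lem}

\begin{proof}
If both vanish then $g(\eps')=g(\eps'')=g(\eps_1,\eps_2)$. Invariance under this shear makes $g$ a function of $\eps_1$ alone, so by symmetry $g=0$.
\end{proof}

For $v\in\Z+\half$ define a polynomial of degree $d(v)=\half(v^2-\frac14)$ by
$$
p_v(X):=\prod_{i,j\ge0,\ i+j\le|v|-3/2}\Big(X+\operatorname{sgn}(v)\big((i+\half)\eps_1+(j+\half)\eps_2\big)\Big).
$$
Comparing the cohomology of $\cO\big((v+\half)C\big)$ with that of $\cO$ in \eqref{GRR} gives
\beq{pv}
e^{-\BB_v\gamma}=p_v,\qquad\BB_v\varrho=-d(v),\qquad p_{-v}(-X)=(-1)^{d(v)}p_v(X).
\eeq

\subsection{Vacua}
\begin{defn}\label{vac}
A \emph{vacuum} with parameters $\Phi_0,\Phi_1\ne0$ is an even series
$$
F(\eps_1,\eps_2;h,\mu)=\Big(\frac{h^2}2-\frac{3\mu^2}2+\frac{\eps^2}4\Big)\log\mu+\mu^2f\Big(\frac{\eps_1}\mu,\frac{\eps_2}\mu,\frac h\mu\Big),
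$$
with $f$ a power series symmetric in its first two arguments, such that
\beq{beq}
\sum_{v\in\frac12-c+2\Z}p_v(h)\,\exp\big(\BB_{(v,\frac12)}F\big)\ =\ \Phi_c\qquad(c=0,1).
\eeq
\end{defn}

Our coefficients will be Laurent series in $q^{1/4}$. The terms of $f$ of degree $\le2$ may also involve logarithms of constants, such as $\log q$ or $i\pi$.

Here is the first example. Let $\cF_n$ be the moduli space of rank 2 framed sheaves on the plane with $c_2=n$ and framing weights $\pm a$. Let $\widehat\cF_N$ be its analogue on the blow up, with $c_1=cC$ and $N=c_2-c_1^2/4\in\Z+c/4$. Put
$$
Z^{\mathrm{ad}}:=\sum_nq^n\int_{\cF_n}e\big(T^*\otimes e^{\mu+\eps/2}\big).
$$
The cohomological limit of the $\chi_y$ blow-up formula of \cite{KLT}, as recalled in \cite[Section 1.3]{AKL}, is
\beq{KLT}
\sum_Nq^N\int_{\widehat\cF_N}e\big(T^*\otimes e^{\mu+\eps/2}\big)\ =\ (-1)^c\,\frac{\theta_c}{\beps(q)^2}\,Z^{\mathrm{ad}}.
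\eeq
The sign is $(-1)^{\dim\widehat\cF_N}$, from using $T^*$ instead of $T$. With $h=\mu-2a$, define
$$
F^{\mon}:=-a^2\log q+F^{\mathrm{vec}}-\gamma(\mu)-\gamma(\mu+2a)+i\pi\varrho(h)+\eps_1\eps_2\log Z^{\mathrm{ad}}.
$$

\begin{lem}\label{monvac}
$F^{\mon}$ is a vacuum with $\Phi_c=\theta_c/\beps(q)^2$.
\end{lem}

\begin{proof}
It has the right form by Lemma \ref{univ} and homogeneity. The tangent weights of $\cF_n$ come in pairs $\eps/2\pm w$, and each pair contributes $(\mu^2-w^2)/(\eps^2/4-w^2)$. So $Z^{\mathrm{ad}}$ is unchanged on negating $\eps_1,\eps_2,a$. It is also symmetric under $a\mapsto-a$, so $F^{\mon}$ is even.

A fixed point of $\widehat\cF_N$ is a flux $k\in\Z+c/2$ for $a$, together with a fixed framed sheaf on each of the two charts \cite{NY1}. By \eqref{pv}, the fixed points with flux $k$ contribute
$$
(-1)^{d(2k+\frac12)+d(v)}\,p_v(h)\exp\big(\BB_{(v,\frac12)}F^{\mon}\big)\,Z^{\mathrm{ad}},\qquad v=\half-2k,
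$$
to \eqref{KLT}. The first sign is the one in \eqref{vec}, and the second cancels the effect of $i\pi\varrho(h)$. Their product is $(-1)^{4k^2}=(-1)^c$.
\end{proof}

\subsection{Uniqueness}
\begin{prop}\label{unique}
There is a series $G(r)\in\Q[r][\![b,K,c_2]\!]$, starting in degree 3 and invariant under $(r,b)\mapsto(-r,-b)$, such that every vacuum satisfies
$$
\rho_*\Big(\exp\pi_*F\big(b,1+\tfrac K2\big)\cap[S_\beta]^{\vir}\Big)\ =\ \cA^{\,\chi}\,\langle\beta\,|\,\Phi_0,\Phi_1\rangle,\qquad\cA:=e^{12f_e}\big|_{h=0}.
$$
\end{prop}

\begin{proof}
We first show that $x=\Phi_1/\Phi_0$ determines the terms of $f$ of degree $\ge3$. Set
$$
Q=he^{-\partial_h^2F_0},\quad Y=e^{-\frac12\partial_h\partial_\mu F_0},\quad N=e^{-\frac18(\partial_h^2+\partial_\mu^2)F_0+f_e-f_K}.
$$
These are power series in $s=h/\mu$, and $Q$ has a simple zero. By \eqref{taylor}, the degree 0 part of \eqref{beq} is
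\beq{lead}
N\sum_{v\in\frac12-c+2\Z}Q^{d(v)}Y^v=\Phi_c.
\eeq
The ratio of these two equations determines $Y$ as a series in $Q$,
$$
\log Y=-\log x+(x^{-2}-x^2)\,Q+\cdots.
$$
Computing $\partial_h^2\partial_\mu F_0$ from $Q$ and from $Y$ gives $s=-2Q\,\partial_Q\log Y$. Hence $x^4\ne1$, the series $Q(s)$ is determined, and
\beq{hQ}
e^{\partial_h^2F_0}\big|_{h=0}=2\mu\,(x^2-x^{-2}).
\eeq
This fixes the third derivatives of $F_0$. Then \eqref{lead} fixes the first derivatives of $f_e-f_K$.

Now let $j\ge2$ be even, and argue by induction. If $j\ge4$, the degree $j-2$ part of \eqref{beq} determines $\BB_0F_j$. By \eqref{enter} the degree $j-1$ parts are two linear equations for $\partial_h\int_CF_j$ and $\partial_\mu\int_CF_j$. After dividing by $\Phi_c$ their coefficients at $h=0$ are $(\pm\half,\half)$, so we can solve them. For $j=2$ this gives the derivatives of $f_e+f_K$. For $j\ge4$ the series $\int_CF_j$ is homogeneous of degree $2-j\ne0$ in $(h,\mu)$, so it is determined by its derivatives. Lemma \ref{inj} then determines $F_j$.

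So the terms of $f$ of degree $\ge3$ are universal, with coefficients in $\Q[x^{\pm1},(1-x^4)^{-1}]$. Define $G$ to be the part of $F(b,1+K/2)$ of degree $\ge3$ in $b,K,c_2$. It does not involve the terms of $f$ of degree $\le2$.

By \eqref{pv}, $F+i\pi\varrho(h)+i\pi h\mu$ is a vacuum with ratio $ix$, and $F(-h,\mu)+i\pi\varrho(h)$ is one with ratio $1/x$. Apply this to $F^{\mon}$, whose ratio $x=2q^{1/4}+\cdots$ is transcendental. We find that $G$ depends only on $x^4$, and is invariant under $(x,b)\mapsto(1/x,-b)$. It is regular at $x=0$, since for $F^{\mon}$ its coefficients are power series in $q$. So it is also regular at $x=\infty$, and its coefficients are polynomials in $r$.

It remains to push down the degree 2 part of $F(b,1+K/2)$. Using $b^2=2d_\beta+K^2/4$ and $e=12\chi-K^2$, we get the value at $(h,\mu)=(0,1)$ of
$$
d_\beta\,\partial_h^2F_0-bK\log Y+12\chi f_e-K^2\log N.
$$
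There $Y=1/x$ and $N=\Phi_0\,x^{1/2}$. With \eqref{hQ} this gives the prefactor in \eqref{bracket}.
\end{proof}

The first step of the recursion gives, at $(h,\mu)=(0,1)$,
$$
\partial_h^3F_0=-\tfrac32r,\qquad\partial_h(f_e-f_K)=\tfrac1{16}r,\qquad\partial_h(f_e+f_K)=-\tfrac5{16}r,
$$
and so \eqref{G3}. The symmetry of $G$ and Lemma \ref{dual} give
\beq{swap}
\langle K-\beta\,|\,\Phi_0,\Phi_1\rangle\ =\ (-1)^\chi\,\langle\beta\,|\,\Phi_1,\Phi_0\rangle\quad\text{in }\bar A(B).
\eeq

\section{The monopole branch}\label{monsec}

\begin{prop}\label{monprop}
The monopole branch contributes $\frac12\sum_{\beta\equiv K-L}V_\beta$ to $\ZZ_L$.
\end{prop}

\begin{proof}
A fixed pair with $\phi\ne0$ has $E=I_0L_0\oplus I_1L_1$, where $\phi$ takes the first summand to the second \cite{TT1}. So $L_0^{-1}L_1K\t=\cO(\cD)$ for a curve $\cD$ of class $\beta\equiv K-L$ mod 2. Stability says $\beta H<KH$. Equality is excluded by parity, and classes with $\beta H>KH$ give zero by Lemma \ref{dual}, so we can drop this condition. The derived fixed locus is the space $\PP(W')$ of Lemma \ref{nest}.

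Put $\mu=c_1(\t)+K/2=1+K/2$ and $2a=c_1(L_0L_1^{-1})$, so that $h=\mu-2a$ equals $b$. The virtual normal bundle is the moving part of
$$
R\Hom_\pi(E,E\otimes K\t)_0-R\Hom_\pi(E,E)_0.
$$
Write each term as the corresponding expression for $L_0\oplus L_1$ minus classes $\mathsf E_{ij}$. The one fixed class of this kind in the first term is $\mathsf E_{01}(\cO(\cD))$, and Lemma \ref{nest} supplies its Euler class. So the integrand over the Hilbert schemes is a multiplicative tautological series. Its value on $\C^2$ is $Z^{\mathrm{ad}}$, by localisation on $\cF_n$ with respect to the framing torus.

We have $n=n_0+n_1-a^2$. By Lemma \ref{univ}, \eqref{GRR} and \eqref{vec}, the class $\beta$ therefore contributes
$$
(-1)^{\chi(\beta-K)+\chi(\beta)}\,\rho_*\Big(\exp\pi_*F^{\mon}\big(b,1+\tfrac K2\big)\cap[S_\beta]^{\vir}\Big)
$$
to $\sum\VW_nq^n$. The sign is $(-1)^{L^2}=(-1)^{\vd+\chi}$. So by Lemma \ref{monvac} and Proposition \ref{unique}, its contribution to $\sum(-1)^{\vd}\VW_nq^n$ is
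$$
(-\cA)^\chi\,\big\langle\beta\,\big|\,\theta_0/\beps^2,\,\theta_1/\beps^2\big\rangle.
$$

The series $\cA$ is universal, with constant term $-\half$ by the definition of $F^{\mon}$. It can be read off from the known answer for a single surface \cite[Section 1.4]{AKL}, where it comes from the K3 calculation of \cite{TT2}. For a quintic with $L=H=K$, that result says the monopole part of $2\ZZ_L$ is $(2\eta(2\tau)^{12})^{-\chi}(\theta_1/\eta^2)^{-K^2}$. Only $\beta=0$ contributes in this case, so $-\cA=\half\beps(q^2)^{-12}$.
\end{proof}

\section{One flavour}\label{flav}

Pairs will lead us to a different integral over $\cF_n$. Let $\cE$ be the universal sheaf and $\cV=H^1(\cE(-\ell_\infty))\otimes e^{m-\eps/2}$, a bundle of rank $n$. With $h=m-a$ and $T=\log\Lambda$, we write for the rest of the paper
$$
F(h,m,T):=-a^2T+F^{\mathrm{vec}}-\gamma(m+a)+\eps_1\eps_2\log Z,\qquad Z:=\sum_n\Lambda^n\!\int_{\cF_n}e(\cV).
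$$
We expand it in $h,\eps_1,\eps_2$. Giving $\Lambda$ degree 3, it is homogeneous of degree 2 apart from logarithms. Our aim is to continue it from $\Lambda/m^3=0$ to a second point of a rational curve.

\subsection{Correlators}
On $\widehat\cF_N$ we normalise $\cE$ by $(\det\cE)^{-1/2}$. Let $\cV_w$ be the analogue of $\cV$ in which $m$ has flux $w$; we use $w=\pm\half$ when $c=0$ and $w=0$ when $c=1$. It has rank $N-c/4$. Define
$$
\langle P\rangle:=\frac1Z\sum_n\Lambda^n\!\int_{\cF_n}P\,e(\cV),\qquad\langle P\rangle_w:=\frac1Z\sum_N\Lambda^N\!\int_{\widehat\cF_N}P\,e(\cV_w).
$$
The \emph{descendents} are the classes $\ch_k(\cE|_0)$ on $\cF_n$, and $\ch_k(\cE)/[C]$ and $\ch_k(\cE)/[\widehat\C^2]$ on $\widehat\cF_N$. Put $\uu=\ch_2(\cE|_0)=a^2-n\eps_1\eps_2$ and $\lambda=m\Lambda$.

\begin{prop}\label{omega}
For a polynomial $P$ in the descendents there is a unique $\Omega(P)$, respectively $\Omega_w(P)$, in $\Q(\eps_1,\eps_2)[\uu,\lambda,\Lambda]$ with
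$$
\langle P\rangle=\langle\Omega(P)\rangle,\qquad\text{respectively}\qquad\langle P\rangle_w=\Lambda^{c/4}\langle\Omega_w(P)\rangle.
$$
If $P$ involves only slant products with $[C]$, then $\Omega_w(P)$ is polynomial in the $\eps_i$. Setting $\Lambda=0$ gives the unique polynomials with the same property for the integrals without $e(\cV)$, counted by $\lambda$ in place of $\Lambda$.
\end{prop}

\begin{proof}
Let $\cY(X)=e(\cE|_0\otimes e^X)=X^2+c_2+c_3X^{-1}+\cdots$, where $c_k=c_k(\cE|_0)$. The fixed points of $\cF_n$ are pairs of partitions. Nekrasov's $qq$-character identity \cite{Ne} says that the poles of
$$
\big\langle\,\cY(X+\eps)+\Lambda\,(m-X-\eps/2)\,\cY(X)^{-1}\big\rangle
$$
cancel in pairs. Precisely, the pole of the second term at a fixed point, due to an addable box of weight $-X$, cancels that of the first term at the fixed point with this box added. Adding the box subtracts $(1-e^{-\eps_1})(1-e^{-\eps_2})e^{-X}$ from $\ch(\cE|_0)$. Let $P^X$ be the result of this substitution in $P$. Then
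$$
\big\langle P\,\cY(X+\eps)+\Lambda\,(m-X-\eps/2)\,P^X\,\cY(X)^{-1}\big\rangle
$$
is also a polynomial in $X$. For $k\ge3$ the vanishing of its $X^{2-k}$ coefficient expresses $\langle c_kP\rangle$ through correlators of lower degree in the $c_i$. By induction we get $\Omega(P)\in\Q[\eps_1,\eps_2,\uu,m,\Lambda]$.

On the blow up we use the structure theorem of Nakajima-Yoshioka \cite[Theorem 2.6]{NY3}. Let $\Psi$ be $e(\cV_w)$ times the exponential of a formal linear combination of descendents. The theorem states that
$$
\int_{\widehat\cF_N}\Psi\ =\ \sum_{j\ge0}\int_{\cF_{N-c/4-j}}\Psi\,\Omega_j,
$$
where the $\Omega_j$ are independent of $N$, and each of their coefficients in the formal variables is a polynomial in $\eps_1,\eps_2,m$ and the $c_k$. By homogeneity each such coefficient vanishes for large $j$. Together with the first paragraph this gives $\Omega_w(P)$.

Finally $\langle g(\uu)\rangle=g(a^2)+O(\Lambda)$, so the coefficients of $\Lambda^j$ in $\Omega$ and $\Omega_w$ can be solved for one at a time. This proves uniqueness. It also shows they have degree $\le j$ in $m$, because this holds for the coefficients of $\langle P\rangle$ and $\Lambda^{-c/4}\langle P\rangle_w$. The last claim is the limit $m\to\infty$ with $\lambda$ fixed.
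\end{proof}

Inserting $\exp(-t\ch_2(\cE)/[C])$ gives $T$ the flux $t$. Localising as in Lemma \ref{monvac}, for $w=0,\half$ we get
\beq{Theta}
\Theta_w(t):=\big\langle e^{-t\ch_2(\cE)/[C]}\big\rangle_w=\sum_{v\in\Z+\frac12}(-1)^{v-\frac12}p_v(h)\exp\big(\BB_{(v,w,t)}F\big).
\eeq
The same holds for $w=-\half$ with the opposite overall sign. The polynomial $\Omega_w$ for the coefficient of $t^i$ has degree $i-c$. If this is less than 3 it cannot involve $\Lambda$, so it is given by the lowest power of $\Lambda$ in \eqref{Theta}. That term is 1 when $c=0$, and $-\Lambda^{1/4}e^{\eps t/4}\sinh(at)/a$ when $c=1$. Hence
\beq{low}
\Theta_{\pm\frac12}=1+O(t^3),\qquad\Theta_0=-\Lambda^{1/4}e^{\eps t/4}\big(t+\tfrac16\langle\uu\rangle t^3\big)+O(t^4).
\eeq
In the same way the $t^3$ and $t^4$ terms of $\Theta_{1/2}$ are linear in $\Lambda$. At $\eps_i=0$ they come from $-\Lambda\big((m+a)e^{2at}+(m-a)e^{-2at}\big)/(2a)^4$, so
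\beq{low2}
\Theta_{\frac12}\big|_{\eps_i=0}=1-\tfrac16\Lambda t^3-\tfrac1{12}\lambda t^4+O(t^5).
\eeq

As in \cite{NY1}, the equation $\Theta_{1/2}=1+O(t^3)$ determines $Z$. Indeed the first coefficient $\delta$ at which two solutions differ satisfies
$$
\eps_1^i\,\delta(\eps';m+\eps_1/2)+\eps_2^i\,\delta(\eps'';m+\eps_2/2)=0\qquad(i=1,2),
$$
and so vanishes. Negating the $\eps_i$ turns the equation for $w=-\half$ into that for $w=\half$. Therefore $F$ \emph{is even}.

\subsection{The elliptic curve}
We next solve these equations to leading order, following \cite{FS,GNY}. Put
$$
u=-\partial_TF_0,\quad\zeta=-\partial_hu,\quad Q=he^{-\partial_h^2F_0},\quad y=e^{\frac12\partial_h\partial_mF_0}.
$$
At $h=0$ we have $\zeta=2m+O(\Lambda)$ and $y=\Lambda/(2m)^3+O(\Lambda^2)$. Let
$$
\vartheta(Y)=\sum_{v\in\Z+\frac12}(-1)^{v-\frac12}Q^{d(v)}Y^{-v}
$$
be the odd theta function. By \eqref{taylor}, at $\eps_i=0$,
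\beq{Theta0}
\Theta_w(t)=e^{-\frac18\partial_h^2F_0+f_e-f_K}\ \vartheta\big(y^{2w}e^{\zeta t}\big)\ e^{-\frac12(w\partial_m+t\partial_T)^2F_0}.
\eeq
Let $\wp$ be the Weierstrass function of the Tate curve $\C^*/Q^\Z$ for the coordinate $t=\zeta^{-1}\log Y$. Then $\partial_t^2\log\Theta_w+\wp(y^{2w}e^{\zeta t})$ is independent of $t$ and $w$. By \eqref{low} for $w=0$ it equals $u/3$. Now \eqref{low2} gives
\beq{SW}
u=3\wp(y),\qquad\Lambda=\wp'(y),\qquad\lambda=\half\wp''(y).
\eeq
These lie in the ring
$$
R:=\Q\big[y^{\pm1},(1-y)^{-1},\zeta^{\pm1}\big][\![Q]\!],
$$
where $\zeta$ has degree 1. At $Q=0$ they are
\beq{nodal}
\frac u{\zeta^2}=\frac14+\frac{3y}{(1-y)^2},\qquad\frac\Lambda{\zeta^3}=\frac{y(1+y)}{(1-y)^3},\qquad\frac\lambda{\zeta^4}=\frac{y(1+4y+y^2)}{2(1-y)^4}.
\eeq

The functions $(u,\Lambda,\lambda)$ are coordinates on the universal affine Weierstrass cubic, with
$$
g_2=\tfrac43u^2-4\lambda,\qquad g_3=-\tfrac8{27}u^3+\tfrac43u\lambda-\Lambda^2.
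$$
Since $(Q,\zeta)\mapsto(g_2,g_3)$ is \'etale, and $y$ is a coordinate on the smooth locus of the nodal fibre, they are \'etale coordinates on $R$. In them $\partial_h=-\zeta\partial_u$. Differentiating $g_2^3-27g_3^2=\zeta^{12}Q\,\beps(Q)^{24}$ gives
\beq{hQ2}
\frac hQ\,\Big|_{Q=0}\ =\ \frac1{\partial_hQ}\,\Big|_{Q=0}\ =\ \frac{\zeta(1-y)^4}{y^2}\,,
\eeq
which is a unit. So we can integrate $\partial_hh=1$ in $R$, order by order in $Q$. Thus $h\in R$ is a unit times $Q$, and $(h,\Lambda,\lambda)$ are also \'etale coordinates. In these,
\beq{ders}
\partial_m=\Lambda\partial_\lambda,\qquad\partial_T=\Lambda\partial_\Lambda+\lambda\partial_\lambda.
\eeq
So $\partial_h,\partial_m,\partial_T$ all preserve $R$. The involution
$$
\sigma\colon(Q,y,\zeta)\longmapsto(Q,\,1/y,\,-\zeta)
$$
fixes $u,\Lambda,\lambda$ and negates $h$.

Writing $\beps=\beps(Q)$ for the moment, we claim that
\beq{exps}
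e^{f_e-f_K}=\frac{\Lambda^{1/4}(h/Q)^{1/8}}{\zeta\beps^3},\quad e^{\frac18\partial_m^2F_0}=\frac{\Lambda^{1/4}\vartheta(y)}{\zeta\beps^3},\quad e^{12f_e}=\frac{\Lambda^2\,h/Q}{\zeta^6\beps^{24}}.
\eeq
The first two follow from \eqref{low}, \eqref{Theta0} and Jacobi's identity $\sum(-1)^{v-\frac12}vQ^{d(v)}=\beps^3$. For the third, take the degree 1 part of $\Theta_0(0)=0$. As $p_v(h)=h^{d(v)}\big(1+\eps vd(v)/3h+\cdots\big)$, it reads
$$
\partial_h(f_e+f_K)=\tfrac1{24}\partial_h\log\big(h/Q\beps^{24}\big).
$$
So $e^{24(f_e+f_K)}Q\beps^{24}/h\Lambda^2$ is independent of $a$. It is a power series in $\Lambda$ with constant term 1. Its other coefficients lie in $\Q[m,a^{\pm1}]$ and have negative degree, so they vanish. This proves \eqref{exps}.

\subsection{All orders}
Call a derivative of $F_j$ with respect to $h,m,T$ \emph{regular} if $j\ge4$, or if $j=2$ and it has order $\ge1$, or if $j=0$ and it either has order $\ge3$ or involves $\partial_T$.

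\begin{prop}\label{reg}
Every regular derivative has coefficients in $R$. The involution $\sigma$ multiplies it by $(-1)^i$, where $i$ is the number of times $\partial_h$ occurs.
\end{prop}

\begin{proof}
For $j\le2$ this follows from the definitions of $u,Q,y$ and \eqref{exps}, since $y^{1/2}\vartheta(y)$ is a unit in $R$ and $\vartheta(1/y)=-\vartheta(y)$.

Let $j\ge4$, assume the result below $j$, and put $g=\int_CF_j$. Divide \eqref{Theta} by the two exponential factors in \eqref{Theta0} at $t=0$, and use \eqref{enter} and \eqref{low}.
\begin{itemize}
\item Degree $j-2$ of $\Theta_{1/2}(0)$ determines $\BB_0F_j$, with coefficient $\vartheta(y)$.
\item Degree $j-1$ of $\Theta_0(0)$ determines $\partial_hg$, with coefficient $\beps^3$.
\item Degree $j-1$ of the $t^2$ term of $\Theta_0$ then determines $\partial_Tg$, with coefficient $-\zeta\beps^3$.
\item Degree $j-1$ of $\Theta_{1/2}(0)$ determines $\partial_mg$, with coefficient $\half\vartheta(y)$.
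\end{itemize}
These coefficients are units and all other terms are in $R$, up to a common factor $y^{1/2}$. So the four quantities have coefficients in $R$. By \eqref{pv}, applying $\sigma$ and replacing $v$ by $-v$ just changes the sign of each equation. So they also have the stated parities.

Euler's relation $(2-j)g=h\partial_hg+3\partial_Tg+m\partial_mg$ now shows that $g$ is $\sigma$-invariant. Its only possible pole comes from $m=\lambda/\Lambda$, along $y=-1$. Write the polar part as $m\,g_0(h,\lambda)$. Since $\partial_hg$ and $\partial_Tg$ have no pole, $g_0$ is constant. But it is homogeneous of degree $1-j$, so it is zero. We conclude by Lemma \ref{inj}.
\end{proof}

Since $\langle\uu^{k+1}\rangle=-(\partial_TF+\eps_1\eps_2\partial_T)\langle\uu^k\rangle$, it follows that
\beq{ucor}
\langle\uu^k\rangle\in R[\![\eps_1,\eps_2]\!]\quad\text{is $\sigma$-invariant and even.}
\eeq

\subsection{A second vacuum}
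The Higgs field enters through the insertion
$$
\exp\Big(-\int_{\C^2}\sum_k\ch_k(\End_0\cE)\,\gamma^{(k)}(\mu)\Big).
$$
This is the expansion at $\mu=\infty$ of the integrand of $Z^{\mathrm{ad}}$, together with its line bundle factors. The term $k=0$ adds $-3\gamma(\mu)$ to $F$, and the term $4\uu\log\mu$ replaces $\Lambda$ by $\Lambda\mu^4$. Let $\mathsf A$ be what remains: a power series in $1/\mu$ with constant term 1, whose coefficients are polynomials in the descendents. Put $A=\eps_1\eps_2\log\langle\mathsf A\rangle$ and
$$
F^{\tot}(h,m,T,\mu):=(F+A)(h,m,T+4\log\mu,\mu)-3\gamma(\mu).
$$
By Lemma \ref{univ}, $A$ is a power series in the $\eps_i$. By Proposition \ref{omega} and \eqref{ucor}, each coefficient of $\mu^{-k}$ lies in $R[\![\eps_1,\eps_2]\!]$ after multiplication by a nonzero polynomial in $\Q[\eps_1,\eps_2]$, and hence already before. So
\beq{AinR}
A\in R[\![\eps_1,\eps_2,1/\mu]\!]\quad\text{is $\sigma$-invariant.}
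\eeq

Now restrict to the divisor $y=-1$, on which $\Lambda=0$. There $\lambda=\zeta^4/16$ at $h=0$, and we choose the root $\lambda^{1/4}=\zeta/2$. So this divisor has ring $\Q[\lambda^{\pm1/4}][\![h]\!]$. By \eqref{ders}, $\partial_h$ and $\partial_T=\lambda\partial_\lambda$ are tangent to it, while $\partial_mR\subset\Lambda R$. Therefore every regular derivative involving $\partial_m$ restricts to zero, as does $\partial_mA$. In particular
\beq{nu}
m^{1/4}y^{1/2}e^{\frac18\partial_m^2F_0}=\frac{\lambda^{1/4}y^{1/2}\vartheta(y)}{\zeta\beps(Q)^3}\quad\text{restricts to }1,
\eeq
because its $h$-derivative vanishes there and its value at $h=0$ is 1.

Define $F^\flat(h,\lambda)$ as follows. For $j\ge4$, $F_j^\flat$ is the restriction of $F_j$. The term $F_2^\flat$ is given by \eqref{exps} with $\lambda$ in place of $\Lambda$. And $F_0^\flat$ is the solution of $\partial_TF_0^\flat=-u$ and $\partial_h^2F_0^\flat=\log(h/Q)$ which is homogeneous up to logarithms. Thus $F^\flat$ has the same regular derivatives as $F$ along $y=-1$. Let $A^\flat$ be the restriction of $A$, and set
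$$
F^{\ins}(h,\mu):=\big(F^\flat+A^\flat\big)\big|_{\lambda^{1/4}=\mu q^{1/4}}-3\gamma(\mu).
$$

\begin{prop}\label{insvac}
$F^{\ins}$ is a vacuum with
$$
\Phi_0=\frac{\theta_0-\theta_1}{2\beps(q)^2},\qquad\Phi_1=\frac{\theta_0+\theta_1}{2\beps(q)^2},\qquad\cA\in\tfrac12q^{3/4}\big(1+q^{1/2}\Q[\![q^{1/2}]\!]\big).
$$
\end{prop}

\begin{proof}
Homogeneity, \eqref{hQ2} and \eqref{exps} give the form required by Definition \ref{vac} and the leading term of $\cA$. The corrections to $\cA$ come from $A^\flat$, and are even in $q^{1/4}$ by $\sigma$-invariance.

The polynomials $\Omega(\mathsf A)|_{\Lambda=0}$ express $Z^{\mathrm{ad}}$ through $\sum\lambda^n\int_{\cF_n}\uu^k$, with $q=\lambda/\mu^4$. Both are even, so by uniqueness $\Omega(\mathsf A)|_{\Lambda=0}$ is even. By \eqref{ucor} so is $A^\flat$, and therefore $F^{\ins}$.

Let $\widehat{\mathsf A}$ be the analogue of $\mathsf A$ on the blow up, where $\mu$ has flux $\half$. For $w=0,\half$, localisation gives
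$$
\sum_v(-1)^{v-\frac12}p_v(h)\exp\big(\BB_{(v,w,0,\frac12)}F^{\tot}\big)\ =\ \Lambda^{c/4}\,\frac{\langle\Omega_w(\widehat{\mathsf A})\rangle}{\langle\Omega(\mathsf A)\rangle}\,,
$$
after renaming $\Lambda\mu^4$ as $\Lambda$. Divide by $\Lambda^{c/4}$. By Proposition \ref{reg}, \eqref{exps}, \eqref{ucor} and \eqref{AinR}, both sides then lie in $R[\![\eps_1,\eps_2,1/\mu]\!]$. So we may restrict to $y=-1$ and multiply by $\lambda^{c/4}$.

The right hand side now depends only on the polynomials $\Omega|_{\Lambda=0}$. By \eqref{KLT} and the last part of Proposition \ref{omega}, these satisfy
$$
\lambda^{c/4}\,\Omega_w(\widehat{\mathsf A})\ =\ (-1)^c\,\theta_c\,\beps(q)^{-2}\,\Omega(\mathsf A).
$$
On the left hand side the flux of $m$ drops out, except for the factor $y^{-2wv}e^{-\frac12w^2\partial_m^2F_0}$. When $w=\half$ we use \eqref{nu} to replace this by $y^{\frac12-v}=(-1)^{v-\frac12}$, the power of $m$ turning $F_2$ into $F_2^\flat$. So the two equations become
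$$
\sum_vp_v\,e^{\BB_{(v,\frac12)}F^{\ins}}=\frac{\theta_0}{\beps(q)^2},\qquad\sum_v(-1)^{v-\frac12}p_v\,e^{\BB_{(v,\frac12)}F^{\ins}}=-\frac{\theta_1}{\beps(q)^2}.
$$
Their sum and difference are \eqref{beq}.
\end{proof}

\section{The instanton branch}

Let $D_n=\rho_*\big(c(\Omega^{\vir})\cap[\cM_n]^{\vir}\big)$ be the instanton part of $\VW_n$.

\begin{prop}\label{insprop}
In $\bar A(B)$, the class $(-1)^{\vd}D_n$ is the coefficient of $q^n$ in
$$
4\sum_\beta(-1)^{\beta L}\,\rho_*\Big(\exp\pi_*F^{\ins}\big(b,1+\tfrac K2\big)\cap[S_\beta]^{\vir}\Big).
$$
\end{prop}

The proof takes the next two subsections. Fix $n$. Replacing $L$ by $L+2kH$ changes neither side. So we may assume that $LH>2KH$ and that
$$
\chi(E)=2\chi+\tfrac14(\ell^2-K^2)-n\ >\ 0,\qquad\ell:=L-K.
$$

\subsection{Pairs}
Following \cite{KMT}, consider triples consisting of a torsion-free sheaf $E$ on a fibre, a section $\alpha\in H^0(E)$ and an isomorphism $\det E\cong L$. Call a triple \emph{stable} if $\alpha$ lies in no subsheaf of slope greater than that of $E$. For $\alpha=0$ this says that $E$ is stable. Let $\cP$ be the stack of stable triples.

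\begin{lem}
$\cP$ is a quasi-smooth Deligne-Mumford stack, proper over $B$.
\end{lem}

\begin{proof}
For a single surface this is in \cite{KMT}; we check it over $B$. If $E$ is unstable then its destabilising quotient has a nonzero section, so has degree $\ge0$. Thus $\cP$ is bounded.

Take two stable families $E,E'$ over a discrete valuation ring with uniformiser $\varpi$, and an isomorphism $f$ of their generic fibres. Let $k$ be minimal such that $\varpi^kf$ extends. As $\det f=1$ we have $k\ge0$, and the same $k$ works for $f^{-1}$. Suppose $k>0$. On the special fibre the maps $\varpi^kf^{\pm1}$ then have rank one, compose to zero, and kill the sections. By stability their kernels have slope less than $\half LH$. But the quotient by one kernel embeds in the other, which is a contradiction. So $f$ extends, and $\cP$ is separated with finite stabilisers.

Conversely, after a finite extension any triple over the generic point extends to some triple over the valuation ring. To see this, choose a lattice of determinant $L$ containing $\alpha$ at the generic point of the special fibre, and intersect it with $E$. Now stratify the unstable triples by the Hilbert polynomial of the maximal destabilising subsheaf $E'\subset E$, which contains $\alpha$. The union of the strata above a given one is closed, by properness of Quot schemes. On its complement the given stratum is closed. It is a union of components of the stack of filtrations, because $E'$ is unique and $\Hom(E',E/E')=0$. So this is a well-ordered $\Theta$-stratification, and Langton's algorithm \cite[Theorem 6.5]{AHLH} supplies a stable limit.

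The relative tangent complex is the cone of $R\Hom(E,E)_0\to R\Gamma(E)$. Its $H^2$ is dual to the space of $\psi\colon E\to K$ such that $\alpha\circ\psi$ is a multiple of the identity. If $\alpha\ne0$ this forces $\psi=0$. If $\alpha=0$ then $\psi=0$ because $E$ is stable of slope greater than $KH$.
\end{proof}

Let $\C^*$ scale $\alpha$, with equivariant parameter $m$. Push down to $B$ each component of the total Chern class of $-R\Hom_\pi(E,E\otimes K)_0$, capped with $[\cP]^{\vir}$. The result is polynomial in $m$, so its coefficient of $m^{-\chi(E)}$ is zero. We compute this coefficient by virtual localisation \cite{GP,AKLPR}.

The locus $\alpha=0$ is a $\mu_2$-gerbe over $\cM_n$, with virtual normal bundle $R\pi_*E\otimes e^m$. It contributes $\half D_n$.

The other fixed points have $E\otimes e^m=I_0(\cD)\oplus I_1L(-\cD)\otimes e^{2m}$, with $\alpha$ the equation of $\cD$ and $\beta H<\half LH$. They form the derived zero locus, in $S_\beta\times S^{[n_0]}\times S^{[n_1]}$, of the tautological section of $\pi_*\cO_{Z_0}(\cD)$. The Euler class of this bundle and the moving part of $R\pi_*E$ together give $e(\cV)$ on $\C^2$. So Lemma \ref{univ} applies, with local function $F^{\tot}$. The sign in \eqref{vec} is
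$$
s_\beta=(-1)^{\chi(2\beta-L)}=(-1)^{\chi+\beta K+L(L+K)/2}.
$$
We conclude that $-\half D_n$ is the constant term, in $m$ and $\Lambda$, of
\beq{phi}
\varphi:=\frac{m^{\chi(E)}}{\Lambda^n}\sum_\beta s_\beta\,\rho_*\Big(\exp\pi_*F^{\tot}\big(b,\,m+\tfrac\ell2,\,T,\,1+\tfrac K2\big)\cap[S_\beta]^{\vir}\Big).
\eeq
In $\bar A(B)$ we may sum over the finite set of $\beta$ described after Lemma \ref{dual}. This set is independent of $L$ and preserved by $\beta\mapsto K-\beta$.

\subsection{Residues}
Expand $F^{\tot}$ in $b,\ell,K,c_2$ about $h=0,\ \mu=1$. The only derivatives which survive $\pi_*$ and are not regular are $f_e,\,f_K$ and the second derivatives of $F_0$ in $h,m$. By \eqref{hQ2} and \eqref{exps} they combine with $m^{\chi(E)}\Lambda^{-n}$ to give
\beq{monomial}
\lambda^{\chi(E)}\left(\frac{\zeta(1-y)^4}{y^2}\right)^{\!\chi(\beta)}y^{\,b\ell-\ell^2/2}\,(1-y)^{\ell^2}\,\zeta^{K^2-\ell^2-6\chi}.
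\eeq
By Proposition \ref{reg} and \eqref{AinR}, the remaining factor is a Laurent series in $\zeta$ with coefficients in $\Q[y^{\pm1},(1-y)^{-1}]$ in each codimension. It is invariant under $\sigma$ combined with $b\mapsto-b$. The same operation multiplies \eqref{monomial} by $(-1)^{\chi(\beta)+K^2}$, and $s_{K-\beta}=(-1)^{K^2}s_\beta$. So Lemma \ref{dual} shows that $\varphi$ \emph{is $\sigma$-invariant in} $\bar A(B)$.

Let $\varphi_0(y)$ be the coefficient of $\zeta^0$ in $\varphi$. This is the part of $\varphi$ of degree 0 in $(m,\Lambda)$, so it is a series in the local coordinate $\Lambda/m^3=\Lambda^4/\lambda^3$ at $y=0$. Therefore
$$
D_n=-2\operatorname{Res}_{y=0}\omega,\qquad\omega:=\varphi_0(y)\,d\log\frac{\Lambda^4}{\lambda^3}\,.
$$
The rational form $\omega$ is invariant under $y\mapsto1/y$. It has no poles at the zeros of $\lambda$ in $\C^*$, because $\chi(E)>0$. By \eqref{nodal} its residue at $y=-1$ is $4\varphi_0(-1)$. So the residue theorem gives
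\beq{res}
D_n\ =\ 4\varphi_0(-1)+\operatorname{Res}_{y=1}\omega.
\eeq

At $y=-1$ put $\zeta=2q^{1/4}$, so that $\lambda=q$. As in the proof of Proposition \ref{insvac}, the class $\ell$ drops out except for the sign $(-1)^{b\ell-\ell^2/2}$, and $F^{\tot}$ becomes $F^{\ins}$. Since
$$
s_\beta\,(-1)^{b\ell-\ell^2/2}=(-1)^{\chi+L^2+\beta L}=(-1)^{\vd+\beta L},
$$
the class $(-1)^{\vd}4\varphi_0(-1)$ is the coefficient in Proposition \ref{insprop}.

It remains to show that the residue at $y=1$ vanishes. Replace $L$ by $L+2kH$ for $k\gg0$. By \eqref{res} the residue is independent of $k$. On the other hand \eqref{monomial} is multiplied by
$$
y^{2k\,bH}\left(\frac{1+4y+y^2}{2y}\right)^{k^2H^2+k\,\ell H},
$$
the $s_\beta$ change by a common sign, and each coefficient of the remaining factor is a polynomial in $k$. So the residue is $\pm3^{k^2H^2+k\,\ell H}$ times a polynomial in $k$ with values in $\bar A(B)$. Such a function is constant only if it is zero. This proves Proposition \ref{insprop}.\qed

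\subsection{K3 surfaces}
One series is still unknown, and a single surface determines it.

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{unique}, \ref{insvac} and \ref{insprop}, $(-1)^{\vd}D_n$ is the coefficient of $q^n$ in $4\psi$, where
$$
\psi=\cA^{\,\chi}\sum_\beta(-1)^{\beta L}\Big\langle\beta\,\Big|\,\frac{\theta_0-\theta_1}{2\beps(q)^2},\,\frac{\theta_0+\theta_1}{2\beps(q)^2}\Big\rangle.
$$
Take $B$ to be a point and $S$ an elliptic K3 surface with irreducible fibres $f$ and a section $s$. Then $\psi=\cA^2$. With $H=s+3f$, the choices $L=f$ and $L=s$ realise every $n\in\half\Z$. The moduli space $\cM_n$ is deformation equivalent to $S^{[2n-3]}$ \cite{Yo}. So G\"ottsche's formula and Proposition \ref{insvac} give
$$
\cA=\tfrac12\,q^{3/4}\,\beps(q^{1/2})^{-12}.
$$

For a general family, the exponents $n$ which occur are those with $4n\equiv-L^2$ mod 4. Hence
$$
\sum_n(-1)^{\vd}D_nq^n=\sum_{j=0}^3i^{\,jL^2}\psi(\tau+j).
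$$
The shift $\tau\mapsto\tau+2$ negates $\theta_1$ and $\cA$. So by \eqref{swap} and $KL\equiv L^2$ mod 2, the terms $j$ and $j+2$ are equal. After multiplying by $\half q^{-\chi+K^2/12}$, the even terms give $\sum(-1)^{\beta L}U_\beta$ and the odd terms give $i^{L^2}\sum(-1)^{\beta L}U'_\beta$. Proposition \ref{monprop} supplies the rest of \eqref{formula}.
\end{proof}

\section{S-duality}

\begin{proof}[Proof of Theorem \ref{Sdual}]
The functions $\theta_0,\,\theta_1$ and $\theta_0+i^j\theta_1=\theta_0((\tau+j)/4)$ are modular of weight $\half$, and have no zeros in the upper half plane. The bracket \eqref{bracket} is homogeneous of degree $-K^2$ in $(\Phi_0,\Phi_1)$, with poles only along $\Phi_0\Phi_1(\Phi_0^4-\Phi_1^4)=0$. So each of $V_\beta,U_\beta,U'_\beta$ is a finite sum of cycles times weakly holomorphic modular forms of weight $-6\chi+K^2/2=-e/2$. None of them involves $H$. This proves the first two assertions.

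Consider the two involutions
$$
f|S:=(-1)^\chi(\tau/i)^{e/2}f(-1/\tau),\qquad\widehat f_w:=2^{-b_2/2}\sum_{w'}(-1)^{ww'}f_{w'}.
$$
Write $\ZZ_w=X_w+Y_w+Y'_w$ for the parts of \eqref{formula} involving $V,\,U,\,U'$ respectively. We must show that $\ZZ|S=\widehat\ZZ$. We use
$$
\theta_c(-1/\tau)=(\tau/2i)^{1/2}\big(\theta_0+(-1)^c\theta_1\big),\qquad\eta(-1/\tau)=(\tau/i)^{1/2}\eta(\tau).
$$
Together with \eqref{swap} these give $V_\beta|S=2^{e/2}U_{K-\beta}$. Since $e=b_2+2$,
$$
X_w|S=2^{b_2/2}\sum_{\beta\equiv w}U_\beta=\widehat Y_w.
$$
Applying both involutions gives $Y|S=\widehat X$.

For $U'_\beta$, the transformation sends $(\Phi_0,\Phi_1)$ to $(\tau/i)^{-1/2}(\epsilon^{-1}\Phi_1,\,\epsilon\,\Phi_0)$, where $\epsilon=e^{i\pi/4}$. It multiplies $\eta(\frac{\tau+1}2)^{12}$ by $(\tau/i)^6$. As $G$ depends only on $x^4$, we find from \eqref{bracket} and \eqref{swap} that
$$
U'_\beta|S=\epsilon^{-K^2}\,i^{\beta^2}\,U'_{K-\beta}.
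$$
Using $Kw\equiv w^2$ and $K\beta\equiv\beta^2$ mod 2, this gives
$$
Y'_w|S=\epsilon^{K^2}\sum_\beta i^{-(w+\beta)^2}U'_\beta.
$$
The right hand side is $\widehat{Y'}_w$, by the Gauss sum $\sum_{w'}i^{w'^2}=2^{b_2/2}\epsilon^{\mathrm{sign}}$ of a unimodular lattice and the formula $\mathrm{sign}=K^2-8\chi$.
\end{proof}

\end{document}
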